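# Frozen Pairs and the Limits of Testing and Learning in Ising Ferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Learning the graph of an Ising model, or even testing one of its properties, can require a number of samples exponential in the maximum degree. The standard hard ferromagnets contain a *frozen pair*, that is, two spins which almost never disagree. We prove that, up to polynomial factors, ferromagnets have no other obstruction. Let $1-\delta$ be the largest correlation between distinct spins of a zero-field ferromagnet on $d$ vertices. With no assumption on degree, width or temperature, its couplings can be estimated to accuracy $\varepsilon$ with $\mathrm{poly}(d,1/\delta,1/\varepsilon)$ samples and time, while $1/\delta$ samples are necessary. If all edges have the same known weight $\theta$, then $\mathrm{poly}(1/\delta,1/\theta)\log d$ samples determine the graph. For arbitrary ferromagnets, frozen or not, we give a formula for the total variation distance which is tight up to a polynomial. It determines the sample complexity of every graph property to the same precision. These conclusions fail if negative interactions are allowed. The main tool is an isolation theorem for the random-cluster model.

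**Keywords:** Ising models, minimax testing, structure learning, random-cluster model, correlation inequalities.

## 1. Introduction

A zero-field Ising model on the vertex set $V=\{1,\dots,d\}$ is a law
$$
\mathbb P_J(X=x)\propto\exp\Big(\sum_{u<v}J_{uv}x_ux_v\Big),\qquad x\in\{\pm1\}^d,
$$
where $J$ is symmetric with zero diagonal. The nonzero entries of $J$ are the edges of its graph. The model is a *ferromagnet* if all entries are nonnegative. It is a *simple* ferromagnet if they all lie in $\{0,\theta\}$ for a known $\theta>0$. From $n$ independent observations, one wishes to recover the graph or to decide whether it has a given property.

The general guarantees for these tasks grow exponentially in the *width* $\max_u\sum_v|J_{uv}|$. This is unavoidable in the worst case (Santhanam and Wainwright, 2012), but the width says little about a particular model. A star has width of order $d$ and is easy to learn. Likewise, Neykov and Liu (2019) showed that connectivity and cycle presence can be tested in ferromagnets of any degree, whereas clique size cannot. They asked for tests which handle every property at low temperature, and for impossibility results covering general properties. Behind both requests is the question of which features of a ferromagnet can be seen in a sample of reasonable size.

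We answer this question in terms of the numbers
$$
\delta_{uv}=1-\mathbb E_JX_uX_v=2\,\mathbb P_J(X_u\ne X_v),\qquad \delta(J)=\min_{u\ne v}\delta_{uv}.
$$
If $\delta_{uv}$ is much smaller than $1/n$, the spins $u$ and $v$ agree throughout the sample, and an added edge between them goes unnoticed. We prove the converse. Once frozen spins are merged into blocks, the total coupling between any two blocks can be estimated in polynomial time. Here are three consequences for simple ferromagnets with $\theta$ fixed and no bound on the degree.

**Graph Recovery.** For every graph, with $\delta=\delta(J)$, the number of samples needed to tell it apart from all other graphs satisfies
$$
\delta^{-1}\lesssim n\lesssim \delta^{-C}\log d,
$$
where $C$ is an absolute constant.

**Edge and Vertex Connectivity.** For each fixed $k$, $k$-edge-connectivity can be tested with polynomial samples and time, although both hypotheses contain graphs which cannot be learned. Testing 2-vertex-connectivity takes $e^{\Omega(d)}$ samples.

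**Planarity.** Testing planarity also takes $e^{\Omega(d)}$ samples. For $\theta\ge1$, outerplanarity takes $d^{\Theta(\theta)}$ samples, and so it is neither logarithmic nor exponential in the dimension.

### 1.1. Summary of Contributions

First, we determine the total variation distance between any two ferromagnets up to a polynomial (Theorems 2.3 and 2.4). This gives a necessary and sufficient condition for a property to be testable with polynomially many samples (Corollary 2.5). The property need not be monotone.

Second, we give two estimators whose guarantees involve neither degree nor width. One runs in polynomial time and allows arbitrary nonnegative couplings (Theorem 3.1). The other applies to discrete couplings and has sample size logarithmic in $d$ (Theorem 2.6 and Corollary 2.7).

Third, we show that positivity is essential. With couplings $\pm\theta$, connectivity testing can require exponentially many samples even though all correlations are bounded away from $\pm1$ (Proposition 4.2).

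The positive results rest on Theorem 5.1. It says that if no two vertices of a set are almost surely connected in the random-cluster model, then half of them have a polynomially large chance of being disconnected from all the others. A direct use of the FKG inequality gives only an exponentially small chance.

The exponents in our polynomials are large, and we have not optimized them. For bounded width, the existing algorithms are quantitatively much better.

### 1.2. Related Work

Trees can be learned at any degree (Chow and Liu, 1968). For general graphs, efficient algorithms are due to Bresler (2015), Vuffray et al. (2016), Klivans and Meka (2017) and Wu, Sanghavi and Dimakis (2019). Their bounds are at least exponential in the width, because they need each spin to remain random given all the others. This fails at the center of a star. Gaitonde and Mossel (2024) and Chandrasekaran and Klivans (2025) go beyond bounded width for spin glasses. Anandkumar, Tan and Willsky (2010) treat ferromagnets on sparse random graphs under correlation decay, and ask about growing degrees beyond that regime. Bento and Montanari (2009) showed that several simple algorithms fail under long range correlations.

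Lower bounds built from highly correlated pairs appear in Santhanam and Wainwright (2012), Tandon et al. (2014), Neykov and Liu (2019) and Gangrade, Nazer and Saligrama (2020). Our impossibility results use the same mechanism. The converse is the new part.

Feng, Liu and Yang (2025) bound total variation below by a parameter distance when all conditional marginals are bounded below. Lauritzen, Uhler and Zwiernik (2021) show that the maximum likelihood estimator of a totally positive symmetric binary model exists once every pair disagrees somewhere in the sample. That result is a qualitative precursor of ours. Kelner et al. (2020) used positivity to remove condition number assumptions for Gaussian graphical models.

Our proofs use the conditional correlation inequality of van den Berg, Häggström and Kahn (2006). Lemma 5.2 is the superadditivity argument of Kozma and Nitzan (2024, Lemma 2), applied to the random-cluster model. We do not need their main conjecture, whose random-cluster version is treated by Jiang, Lang and Sun (2026). The weights in Lemma 5.3 are a ghost field, as in Aizenman and Barsky (1987). Contraction of strongly connected parts also occurs in the sampler of Feng, Guo and Zhang (2026). Lemma B.1 is in the spirit of the sampling lemma of Karger, Klein and Tarjan (1995).

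### 1.3. Notation

Throughout $d\ge2$, and $c,C$ are positive absolute constants which may change from line to line. For a vector $a$, a matrix $A$ and disjoint sets $K,L$, put
$$
a(K)=\sum_{u\in K}a_u,\qquad A(K,L)=\sum_{u\in K,\,v\in L}A_{uv}.
$$
We write $\|A\|_{\max}$ for the largest absolute entry and $\langle A,B\rangle=\sum_{u<v}A_{uv}B_{uv}$. The correlation matrix of $\mathbb P_J$ is $\Sigma(J)$, and its empirical version is $\hat\Sigma$. The total variation distance and Kullback–Leibler divergence between $\mathbb P_J$ and $\mathbb P_{J'}$ are $\mathrm{TV}(J,J')$ and $\mathrm{KL}(J,J')$. As in any exponential family,
$$
\mathrm{KL}(J,J')+\mathrm{KL}(J',J)=\langle J-J',\Sigma(J)-\Sigma(J')\rangle. \tag{1.1}
$$

### 1.4. Organization

Section 2 states the information-theoretic results, and Section 3 gives the polynomial time procedures. Section 4 concerns models with negative interactions. Section 5 proves the isolation theorem and the total variation bounds, and Section 6 lists open problems. The appendices contain the quoted facts about the random-cluster model and the remaining proofs.

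## 2. Bounds for Ferromagnets

### 2.1. General Results

For two nonempty families of models $\mathcal J_0,\mathcal J_1$, let $n^*(\mathcal J_0,\mathcal J_1)$ be the least $n$ for which some test has worst case type I and type II errors summing to at most $1/2$. For any $J\in\mathcal J_0$ and $J'\in\mathcal J_1$, that sum is at least $1-n\,\mathrm{TV}(J,J')$. Hence
$$
n^*\ge\frac1{2\,\mathrm{TV}(J,J')}. \tag{2.1}
$$

**Definition 2.1 (Separation).** The separation of a nonempty proper subset $K\subset V$ in a ferromagnet $J$ is
$$
\delta_J(K)=\min_{u\in K,\,v\notin K}\delta_{uv}.
$$

The numbers $\delta_{uv}$ lie in $(0,1]$, satisfy the triangle inequality, and decrease when couplings increase. Two elementary bounds, explained in Appendix A, are
$$
\delta_J(K)\ge e^{-2J(K,K^c)},\qquad \delta_{uv}\le 2\cosh(2\theta)^{-m}. \tag{2.2}
$$
The second holds whenever $u$ and $v$ have $m$ common neighbors through couplings of size at least $\theta$. By the first, $\delta(J)$ is bounded below both for models of bounded width and for forests with bounded couplings.

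If two laws have the same conditional law on an event $F$, their total variation distance is at most the larger of the two probabilities of $F^c$. So if $J$ and $J'$ differ only at the pair $uv$, then
$$
\mathrm{TV}(J,J')\le\tfrac12\max\{\delta_{uv}(J),\delta_{uv}(J')\}. \tag{2.3}
$$
Our main inequality goes in the opposite direction.

**Theorem 2.2 (Stability Without Frozen Pairs).** *Let $J$ be a ferromagnet and let $J'$ be any Ising model, with couplings of any sign and size. Then*
$$
\mathrm{TV}(J,J')\ge c\,\delta(J)^{13}d^{-11}\min\{1,\|J-J'\|_{\max}\}.
$$

There is also a local version, which allows arbitrary freezing inside and outside the sets of interest.

**Theorem 2.3 (Local Stability).** *Let $J,J'$ be as in Theorem 2.2. Let $K,L$ be disjoint nonempty sets and put $\eta=\min\{\delta_J(K),\delta_J(L)\}$. Then*
$$
\mathrm{TV}(J,J')\ge c\,\eta^{13}d^{-28}\min\{1,|J(K,L)-J'(K,L)|\}.
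$$

For two ferromagnets, define the *visible distance*
$$
\Delta(J,J')=\max_{I\in\{J,J'\}}\ \max_{K,L}\ \min\{\delta_I(K),\ \delta_I(L),\ |J(K,L)-J'(K,L)|\},
$$
where $K,L$ range over disjoint nonempty sets. It is large when the total coupling differs between two sets, neither of which splits a frozen pair.

**Theorem 2.4 (Total Variation Between Ferromagnets).** *For any two ferromagnets,*
$$
c\,d^{-28}\Delta(J,J')^{14}\le \mathrm{TV}(J,J')\le 2d^2\Delta(J,J').
$$

**Corollary 2.5 (Testability Criterion).** *Let $\mathcal J_0,\mathcal J_1$ be families of ferromagnets, and let $\Delta$ be the infimum of $\Delta(J,J')$ over $J\in\mathcal J_0$ and $J'\in\mathcal J_1$. Then*
$$
\frac1{4d^2\Delta}\le n^*(\mathcal J_0,\mathcal J_1)\le\Big(\frac d\Delta\Big)^C.
$$

The lower bound follows from (2.1), and the test is given in Section 3.1. Thus a property is testable with polynomially many samples if and only if $1/\Delta$ is polynomially bounded.

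For discrete couplings, the powers of $d$ in Theorem 2.2 can be removed.

**Theorem 2.6 (Dimension-Free Correlation Gap).** *Let $0<\theta\le1$. Let $J\neq J'$ be ferromagnets such that every nonzero entry of $J-J'$ has absolute value at least $\theta$. Then*
$$
\|\Sigma(J)-\Sigma(J')\|_{\max}\ge c\,(\theta\,\delta(J))^{90}.
$$

The corresponding gap of Santhanam and Wainwright (2012, Lemma 6), on which the general tests of Neykov and Liu rely, is exponentially small in the width. Theorem 2.6 gives a new guarantee for their correlation decoder.

**Corollary 2.7 (Graph Recovery).** *Consider simple ferromagnets with weight $\theta$. Let $\hat J$ minimize $\|\Sigma(J')-\hat\Sigma\|_{\max}$ over all of them. For every such $J$ and $0<\alpha\le1/2$, we have $\mathbb P_J(\hat J=J)\ge1-\alpha$ provided*
$$
n\ge C\big((\theta\wedge1)\,\delta(J)\big)^{-180}\log(d/\alpha).
$$
*Conversely, for every such $J$ there is a simple ferromagnet $J'\ne J$ with $n^*(\{J\},\{J'\})\ge e^{-2\theta}/\delta(J)$.*

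*Proof.* By Hoeffding's inequality, $\|\hat\Sigma-\Sigma(J)\|_{\max}\le\sqrt{2\log(d^2/\alpha)/n}$ with probability at least $1-\alpha$. This is less than half of the gap in Theorem 2.6.

For the converse, add or delete the edge at a pair attaining $\delta(J)$. This multiplies $\delta_{uv}$ by at most $e^{2\theta}$. Now apply (2.3) and (2.1). ∎

### 2.2. Examples

In both examples, the two families consist of all simple ferromagnets with and without the stated property.

**Example 2.8 (Edge and Vertex Connectivity).** *For $k$-edge-connectivity, $\Delta\ge\min\{\theta,e^{-2k\theta}\}$. For 2-vertex-connectivity and $d\ge 6$, $n^*\ge\frac14\cosh(2\theta)^{d/2-2}$.*

*Proof.* A graph $J$ which is not $k$-edge-connected has a cut $(K,K^c)$ with fewer than $k$ edges. By (2.2), $\delta_J(K)=\delta_J(K^c)\ge e^{-2k\theta}$. Every $k$-edge-connected $J'$ has $J'(K,K^c)-J(K,K^c)\ge\theta$.

For the second claim, take two cliques with at least $d/2$ vertices each which cover $V$ and share exactly one vertex $w$. Choose $u,v\ne w$ from different cliques. Adding $uv$ makes the graph 2-vertex-connected, while $\delta_{uv}\le\delta_{uw}+\delta_{wv}\le4\cosh(2\theta)^{-(d/2-2)}$. Apply (2.3) and (2.1). ∎

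**Example 2.9 (Planarity).** *For planarity and $d\ge5$, $n^*\ge\frac14\cosh(2\theta)^{\lfloor (d-5)/2\rfloor}$. For outerplanarity, $\theta\ge1$ and $d\geq 8$,*
$$
\tfrac14(d/8)^\theta\le n^*\le d^{C\theta}.
$$

*Proof.* Delete an edge $uv$ from $K_5$ and let $w$ be a third vertex. Add $\lfloor(d-5)/2\rfloor$ paths of length two parallel to each of $uw$ and $wv$. This graph is planar, and adding $uv$ destroys planarity. Conclude as in Example 2.8.

For the outerplanar upper bound, complete the graph to a triangulated $d$-gon. Its dual tree has a node of degree three for each triangle and a leaf for each side. Every node is within distance $\log_2d$ of a leaf. Two vertices $u,v$ split the sides into two arcs. Color each node by the arc containing a nearest leaf. Some adjacent nodes have different colors, so two leaves in different arcs are within distance $2\log_2d+1$. The edges crossed by the path between them form a cut separating $u$ from $v$. By (2.2), $\delta(J)\ge e^{-2\theta}d^{-6\theta}$. Corollary 2.5 applies, with singletons for $K$ and $L$.

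For the lower bound, let $F_0$ be an edge. Obtain $F_{k+1}$ by joining two copies of $F_k$ in series and adding an edge between the two end vertices. The odds $\rho_k$ that the end spins of $F_k$ agree satisfy
$$
\rho_{k+1}=e^{2\theta}\,\frac{\rho_k^2+1}{2\rho_k}\ge2^\theta\rho_k.
$$
Take $k=\lfloor\log_2d\rfloor-2$, so that $\rho_k\ge(d/8)^\theta$. In a four-cycle $w,u,w',v$ with chord $ww'$, replace the sides $wu$ and $wv$ by copies of $F_k$, and leave the unused vertices isolated. This graph is outerplanar and has $\mathbb P(X_u\ne X_v)\le2/\rho_k$. Adding $uv$ creates a $K_4$. Apply (2.3) and (2.1). ∎

## 3. Polynomial Time Algorithms for Ferromagnets

### 3.1. General Algorithm

We use the Boltzmann machine rule of Ackley, Hinton and Sejnowski (1985), restricted to nonnegative couplings. The restriction makes every step efficient. Indeed, any zero-field ferromagnet can be sampled within total variation $\varepsilon$ in time polynomial in the input size and $1/\varepsilon$ (Randall and Wilson, 1999, building on Jerrum and Sinclair, 1993).

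> **Algorithm 1 (Ferromagnetic Fit).**
>
> **Input:** samples $X^{(1)},\dots,X^{(n)}$ and $\alpha\in(0,1/2]$.
>
> Set $\Lambda=\log(nd/\alpha)$ and $J^{(1)}=0$.
>
> For $t=1,\dots,n$, draw $Y^{(t)}$ from $\mathbb P_{J^{(t)}}$ within total variation $\alpha/(4n)$. For $u\ne v$, let $J^{(t+1)}_{uv}$ be the projection onto $[0,\Lambda]$ of
> $$J^{(t)}_{uv}+\frac{\Lambda}{2\sqrt n}\big(X^{(t)}_uX^{(t)}_v-Y^{(t)}_uY^{(t)}_v\big).$$
>
> **Return** $\hat J=n^{-1}\sum_{t\le n}J^{(t)}$.

Fitting the distribution in this way is standard convex optimization. Theorem 2.3 is what turns the fit into a statement about the couplings.

**Theorem 3.1 (Estimation of All Visible Couplings).** *Let $J$ be any ferromagnet and put $\varepsilon_n=2d\sqrt\Lambda\,(\log(2/\alpha)/n)^{1/4}$. Algorithm 1 runs in time polynomial in $d,n,1/\alpha$. With probability at least $1-\alpha$ we have $\mathrm{TV}(J,\hat J)\le\varepsilon_n$ and, simultaneously for all disjoint nonempty $K,L$ and both $I\in\{J,\hat J\}$,*
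$$
\min\{1,|\hat J(K,L)-J(K,L)|\}\le\frac{Cd^{28}\varepsilon_n}{\min\{\delta_I(K),\delta_I(L)\}^{13}}. \tag{3.1}
$$
*In particular, for $0<\varepsilon<1$, on this event $\|\hat J-J\|_{\max}\le\varepsilon$ provided*
$$
n\ge\Big(\frac{d}{\varepsilon\,\delta(J)}\Big)^C\log^3(2/\alpha).
$$

The proof is in Appendix C. A dependence on $1/\delta(J)$ is necessary for every $J$. Add $1$ to the coupling of a pair attaining $\delta(J)$. By (2.3) and (2.1), distinguishing the resulting model from $J$ takes at least $1/\delta(J)$ samples.

*Proof of the upper bound in Corollary 2.5.* Take $\alpha=1/4$. Choose $n\le(d/\Delta)^C$ so that $2\varepsilon_n$ is less than the lower bound $cd^{-28}\Delta^{14}$ of Theorem 2.4. Accept the null exactly when some $J\in\mathcal J_0$ has $\mathrm{TV}(J,\hat J)\le\varepsilon_n$. By the triangle inequality, each error has probability at most $1/4$. ∎

This last decision need not be efficient for an arbitrary property. It can be made efficient in the following cases.

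### 3.2. Examples

**Example 3.2 (Null Hypotheses Without Frozen Pairs).** Let $\mathcal P$ be a graph property computable in polynomial time. Suppose that nonzero couplings are at least $\theta$ under both hypotheses, and that every null model has $\delta(J)\ge\delta$. No separation is assumed under the alternative.

Reject if some off-diagonal entry of $\hat\Sigma$ exceeds $1-3\delta/4$. Otherwise evaluate $\mathcal P$ on the graph $\{uv:\hat J_{uv}>\theta/2\}$. When $\|\hat\Sigma-\Sigma(J)\|_{\max}\le\delta/4$, every null model passes the first step, and every model which passes has $\delta(J)\ge\delta/2$. Theorem 3.1 recovers the graph of any such model. The test therefore uses $\mathrm{poly}(d,1/\delta,1/\theta)$ samples and time. By Example 2.9, this covers outerplanarity.

**Example 3.3 (Edge Connectivity).** For simple ferromagnets, declare the graph $k$-edge-connected when the minimum cut of $\hat J$ has weight at least $(k-\frac12)\theta$. Consider a cut whose weight is at most $k\theta$ under either $J$ or $\hat J$. By (2.2) and (3.1), its two weights differ by less than $\theta/2$ once $n\ge(de^{k\theta}/(\theta\wedge1))^C\log^3(2/\alpha)$. Hence the test is correct with probability at least $1-\alpha$, even when the graph cannot be learned.

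## 4. Results for General Models

Theorem 2.2 requires positivity of only one of the two models. This has the following consequence for cycle testing, where the sufficient sample size of Neykov and Liu (2019, Section 4) is exponential in the degree.

**Proposition 4.1 (Cycle Testing With Arbitrary Signs).** *Among models whose nonzero couplings have absolute value in $[\theta,\Theta]$, cycle presence can be tested with $(de^{\Theta}/(\theta\wedge1))^C$ samples.*

*Proof.* Let $J$ be a forest and let $J'$ contain a cycle. After reversing the same set of spins in both models, $J$ is a ferromagnet, and $\delta(J)\ge e^{-2\Theta}$ by (2.2). Also $\|J-J'\|_{\max}\ge\theta$, so Theorem 2.2 bounds $\mathrm{TV}(J,J')$ below. By (1.1) and Pinsker's inequality,
$$
\|\Sigma(J)-\Sigma(J')\|_{\max}\ge \frac{4\,\mathrm{TV}(J,J')^2}{d^2\Theta}.
$$
Choose the hypothesis whose correlation matrices are closest to $\hat\Sigma$, and apply Hoeffding's inequality. ∎

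When neither model is a ferromagnet, pairwise correlations no longer identify the hard cases.

**Proposition 4.2 (Hard Models Without Frozen Pairs).** *Fix $\theta>0$. For all large $m$ there are two models on $d=6m+5$ vertices with couplings in $\{0,\pm\theta\}$, one connected and one disconnected, such that*
$$
\mathrm{TV}(J,J')\le2\cosh(4\theta)\cosh(2\theta)^{-m},
$$
*although in both models $|\Sigma_{uv}|\le\max\{1/2,\tanh4\theta\}$ for all $u\ne v$.*

*Proof.* Start with four hubs. For each pair of hubs, add $m$ vertices joined to one hub by $+\theta$ and to the other by $-\theta$. A last vertex is isolated in $J$, and is joined to all four hubs by $+\theta$ in $J'$. The two laws agree conditionally on the event $F$ that the hub spins sum to zero.

Under $J$, a hub configuration with $N$ disagreeing pairs has weight proportional to $\cosh(2\theta)^{mN}$. The six configurations in $F$ have $N=4$, and the other ten have $N\le3$. Under $J'$ the latter weights gain a factor of at most $\cosh4\theta$. This bounds the probability of $F^c$ in both models and proves the first claim.

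The correlation between two hubs tends to $-1/3$. Every other vertex has degree at most four, so its conditional mean given the other spins is at most $\tanh4\theta$ in absolute value. ∎

## 5. Isolation and Total Variation Proofs from Section 2

Let $\phi$ be the random-cluster measure of the ferromagnet $J$. Its definition and the facts (A1)–(A5) used below are in Appendix A. The connected components of the random graph are called *clusters*, and $W_x$ is the vertex set of the cluster of $x$. We write $x\leftrightarrow Y$ if $W_x$ meets $Y$. By (A1), $\delta_{uv}=\phi(u\nleftrightarrow v)$.

### 5.1. The Isolation Theorem

Call $x\in S$ *isolated in $S$* if $W_x\cap S=\{x\}$, and let $\iota_x(S)$ be the probability of this event. Paths may use vertices outside $S$. Let $\kappa(S)$ be the expected number of clusters meeting $S$.

**Theorem 5.1 (Isolation).** *Let $0<\delta\le1$, and let $S$ be a nonempty set with $\delta_{uv}\ge\delta$ for all distinct $u,v\in S$. Then*

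(i) $\displaystyle\sum_{x\in S}\iota_x(S)\ge\frac{\delta^2}4$;

(ii) $\displaystyle\sum_{x\in S}\iota_x(S)\ge\frac{\delta^2\kappa(S)^3}{64|S|^2}$;

(iii) $\displaystyle\prod_{x\in S}\iota_x(S)\ge\Big(\frac{\delta^3}{11|S|}\Big)^{|S|}$.

We need two lemmas. The first follows Kozma and Nitzan (2024).

**Lemma 5.2 (Superadditivity).** *Let $T\ne\varnothing$ and $Y$ be disjoint vertex sets, and let $o$ be any vertex. Put $w_x=\phi\big(o\leftrightarrow x\mid x\nleftrightarrow Y\cup(T\setminus\{x\})\big)$ for $x\in T$. Then $\sum_{x\in T}w_x\le1$. If $T=\{x,u\}$ and the conditioning event below has positive probability, then*
$$
w_x+w_u\le\phi(o\leftrightarrow x\mid x\leftrightarrow u,\ x\nleftrightarrow Y).
$$

*Proof.* Let $M$ be the event that the vertices of $T$ lie in distinct clusters, none of which meets $Y$. Fix $x$, put $Z=Y\cup(T\setminus\{x\})$, and condition on $x\nleftrightarrow Z$. Then $M$ is a decreasing function of the open edges connected to $Z$, while $\{o\leftrightarrow x\}$ is an increasing function of those connected to $x$. By (A5), $w_x\le\phi(o\leftrightarrow x\mid M)$. On $M$ the events $\{o\leftrightarrow x\}$ are disjoint, so
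$$
\sum_{x\in T}w_x\le\phi(o\leftrightarrow T\mid M)\le1.
$$

Now let $T=\{x,u\}$ and condition on $T\nleftrightarrow Y$. The events $\{o\leftrightarrow T\}$ and $\{x\leftrightarrow u\}$ are positively correlated by (A5), and the complement of the latter is $M$. Hence $\phi(o\leftrightarrow T\mid M)\le\phi(o\leftrightarrow T\mid x\leftrightarrow u,\ T\nleftrightarrow Y)$. ∎

For $z\in(0,1]^V$, write $z^W=\prod_{v\in W}z_v$ and define
$$
f_x(z)=\mathbb E\,z^{W_x},\qquad g_{xu}(z)=\mathbb E[z^{W_x};\,x\leftrightarrow u],\qquad b_{xu}(z)=\mathbb E[z^{W_x};\,x\nleftrightarrow u].
$$
The next lemma says that, as $z$ decreases, the weight of a cluster containing two given vertices decays like that of two separate clusters.

**Lemma 5.3 (Two-Vertex Decay).** *If $x\neq u$ and $z\le\bar z$ coordinatewise, then*
$$
g_{xu}(z)\le\frac{g_{xu}(\bar z)}{\delta_{xu}^2}\cdot\frac{f_x(z)}{f_x(\bar z)}\cdot\frac{f_u(z)}{f_u(\bar z)}.
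$$

*Proof.* Assume $\phi(x\leftrightarrow u)>0$, since otherwise both sides vanish. Attach a new leaf to each vertex $v$ with coupling $\operatorname{artanh}(1-z_v)$, and let $Y$ be the set of these leaves. By (A3), the original edges keep their law and the new edges are independently open with probabilities $1-z_v$. Given the original edges, $z^{W_x}$ is thus the probability that $x\nleftrightarrow Y$. It follows that, for each $o\in V$,
$$
z_o\,\partial_o\log g_{xu}=\phi(o\leftrightarrow x\mid x\leftrightarrow u,\ x\nleftrightarrow Y),\qquad
z_o\,\partial_o\log b_{xu}=\phi(o\leftrightarrow x\mid x\nleftrightarrow Y\cup\{u\}).
$$
By Lemma 5.2, the ratio $g_{xu}/(b_{xu}b_{ux})$ is nondecreasing in every coordinate. Finally, $b_{xu}(z)\le f_x(z)$, and the FKG inequality gives $b_{xu}(\bar z)\ge\delta_{xu}f_x(\bar z)$. The same two bounds hold with $x$ and $u$ exchanged. ∎

*Proof of Theorem 5.1.* All weight vectors below equal $1$ outside $S$, and sums over $x,u$ run over $S$. A vertex of $S$ is either isolated in $S$ or connected to another vertex of $S$. Therefore, for every $z$,
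$$
\sum_x\iota_x(S)\ge\sum_xf_x(z)-\sum_{x\ne u}g_{xu}(z). \tag{5.1}
$$

(i) By continuity, choose $z$ constant on $S$ with $\sum_xf_x(z)=\delta^2/2$. Lemma 5.3 with $\bar z\equiv1$ bounds the last sum in (5.1) by $\delta^{-2}(\sum_xf_x(z))^2=\delta^2/4$.

(ii) Put $N=|S|$, $\rho=\kappa(S)/N$ and $\varepsilon=\delta^2\rho^2/8$. Let $\bar z=1-\rho/2$ on $S$. Since $(1-\rho/2)^j\ge1-j\rho/2$ and $j(1-\rho/2)^j\le1/\rho$,
$$
\mathbb E\sum_{W:\,W\cap S\ne\varnothing}\bar z^W\ge\frac{\rho N}2,\qquad \sum_{x\ne u}g_{xu}(\bar z)\le\frac N\rho, \tag{5.2}
$$
where $W$ ranges over clusters.

Write $z_x=\bar z_xe^{h_x}$, and maximize over $h\in(-\infty,0]^S$ the function
$$
\varepsilon\sum_xh_xf_x(\bar z)-\mathbb E\sum_{W:\,W\cap S\ne\varnothing}z^W.
$$
The second term is bounded, so a maximizer exists. The derivative in $h_x$ is $\varepsilon f_x(\bar z)-f_x(z)$. At the maximizer we therefore have $f_x(z)\le\varepsilon f_x(\bar z)$ for all $x\in S$, with equality on $R=\{x:h_x<0\}$.

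A cluster which meets $S$ and avoids $R$ has $\bar z^W=z^W$. The expected total weight of such clusters is at most $\sum_xf_x(z)\le\varepsilon N\le\rho N/4$. By (5.2), the clusters meeting $R$ have expected total $\bar z$-weight at least $\rho N/4$. Hence $\sum_{x\in R}f_x(\bar z)\ge\rho N/4$, and so $\sum_xf_x(z)\ge\varepsilon\rho N/4$. Now (5.1), (5.2) and Lemma 5.3 give
$$
\sum_x\iota_x(S)\ge\frac{\varepsilon\rho N}4-\frac{\varepsilon^2N}{\delta^2\rho}=\frac{\delta^2\rho^3N}{64}.
$$

(iii) For nonempty $T\subseteq S$, put $\Phi(T)=\sum_{v\in T}\log(1/\iota_v(T))$. This vanishes on singletons. If $|T|\ge2$, use (i) to choose $x\in T$ with $\iota_x(T)\ge\delta^2/(4|S|)$, and put $T'=T\setminus\{x\}$. For $v\in T'$,
$$
\iota_v(T)=\iota_v(T')(1-w_v),\qquad w_v=\phi(x\leftrightarrow v\mid v\text{ is isolated in }T').
$$
Lemma 5.2 gives $\sum_vw_v\le1$, and the FKG inequality gives $w_v\le1-\delta$. By convexity, $-\log(1-w)\le w\log(e/\delta)$ on $[0,1-\delta]$. Consequently
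$$
\Phi(T)-\Phi(T')\le\log\frac{4|S|}{\delta^2}+\log\frac e\delta\le\log\frac{11|S|}{\delta^3}.
$$
Remove the vertices of $S$ one at a time and add these bounds. ∎

### 5.2. From Isolation to Stability

In the next two lemmas, the ferromagnet has at most $d$ vertices and $\delta_{uv}\ge\delta$ for all distinct $u,v$. Put
$$
\gamma=\frac{\delta^3}{11d},\qquad p=\frac{\gamma^2}2.
$$

**Lemma 5.4 (Linear Forms).** *For any vector $a$, with probability at least $p$ some cluster $W$ satisfies $|a(W)|\ge\|a\|_1/(2d^3)$.*

*Proof.* Let $S_0$ be the set of all vertices, and define
$$
R_k=\{x\in S_k:\iota_x(S_k)\ge\gamma^2\},\qquad S_{k+1}=S_k\setminus R_k.
$$
By Theorem 5.1(iii), $|S_{k+1}|\le|S_k|/2$. So the first $m$ with $S_m=\varnothing$ satisfies $2^{m-1}\le d$.

Assume $a\ne0$ and put $r=\|a\|_1/(2d^3)$. Let $F$ be the event that $|a(W)|<r$ for all clusters, and suppose that $\phi(F^c)<p$. For $x\in R_k$, let $I_x$ be the event that $x$ is isolated in $S_k$. Then $\phi(I_x\cap F)\ge\phi(I_x)/2$, and on $I_x\cap F$,
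$$
|a_x|\le r+\sum_{y\notin S_k}|a_y|\,\mathbf 1\{y\leftrightarrow x\}.
$$
Taking the conditional expectation given $I_x\cap F$ yields
$$
|a_x|\le r+2\sum_{y\notin S_k}|a_y|\,\phi(y\leftrightarrow x\mid I_x).
$$
By Lemma 5.2, $\sum_{x\in R_k}\phi(y\leftrightarrow x\mid I_x)\le1$ for each $y$. Hence the sums $s_k=\sum_{y\notin S_k}|a_y|$ satisfy $s_0=0$ and $s_{k+1}\le3s_k+rd$. Since $3^{m-1}\le d^2$,
$$
\|a\|_1=s_m\le\tfrac32\,3^{m-1}rd\le\tfrac32rd^3<\|a\|_1,
$$
a contradiction. ∎

**Lemma 5.5 (Quadratic Forms).** *Let $A$ be symmetric with zero diagonal, on at least two vertices. With probability at least $\delta p^2/d\ge c\,\delta^{13}d^{-5}$, there are distinct clusters $W,W'$ with*
$$
|A(W,W')|\ge\frac{\|A\|_{\max}}{4d^6}.
$$

*Proof.* Given that a set is a cluster, the remaining vertices carry the random-cluster measure of the restricted ferromagnet, by (A4). By (A2), its pairs still have separation at least $\delta$. So Lemma 5.4 applies to it.

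Choose $x\ne y$ with $|A_{xy}|=\|A\|_{\max}$. Let $\mathcal W$ be the family of sets $W\not\ni y$ with $|A(W,\{y\})|\ge|A_{xy}|/(2d^3)$. With probability at least $\delta$ we have $x\notin W_y$. Condition on such a value of $W_y$, and apply Lemma 5.4 to the vector $(A_{vy})_{v\notin W_y}$. This gives
$$
\sum_{W\in\mathcal W}\phi(W\text{ is a cluster})\ge\delta p.
$$

Next fix $W\in\mathcal W$ and condition only on $W$ being a cluster. Apply Lemma 5.4 to the vector $(A(W,\{v\}))_{v\notin W}$. With conditional probability at least $p$, some other cluster $W'$ has $|A(W,W')|\ge|A_{xy}|/(4d^6)$. Thus the expected number of clusters with such a partner is at least $\delta p^2$. There are never more than $d$ clusters. ∎

**Lemma 5.6 (From Clusters to Total Variation).** *Let $J$ be a ferromagnet, let $J'$ be any Ising model, and put $A=J'-J$. Suppose that, with $\phi$-probability at least $q$, some two distinct clusters have $|A(W,W')|\ge r$. Then $\mathrm{TV}(J,J')\ge q\min\{1,r\}/16$.*

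*Proof.* Let $\ell(x)=\sum_{u<v}A_{uv}x_ux_v+\text{const}$ be the log-likelihood ratio, so that $\mathrm{TV}(J,J')=\frac12\mathbb E_J|e^{\ell(X)}-1|$. Generate $X$ as in (A1). Condition on a configuration containing such $W,W'$, and on the signs of all other clusters.

The signs $s,s'$ of $W,W'$ are independent and uniform, and the average of $ss'\ell$ over their four values is $A(W,W')$. So $|\ell|\ge r$ with conditional probability at least $1/4$. In that case $|e^\ell-1|\ge1-e^{-r}\ge\min\{1,r\}/2$. ∎

*Proof of Theorem 2.2.* Combine Lemmas 5.5 and 5.6. ∎

*Proof of Theorem 2.3.* Put $A=J'-J$ and $\delta=\eta/(2d)$. Start with singleton blocks. While two blocks have separation less than $\delta$ in the current model, condition on their spins being equal and merge them. Each model obtained in this way is a ferromagnet on the blocks, with couplings $J(B,B')$.

Each step conditions on an event of probability at least $1-\delta/2$, and so changes every $\delta_{uv}$ by at most $\delta$. There are fewer than $d$ steps. Hence a pair with original separation at least $\eta$ keeps separation at least $\eta/2$ and is never merged. At the end, $K$ and $L$ are unions of blocks, and all pairs of blocks have separation at least $\delta$.

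Some blocks $B\subseteq K$ and $B'\subseteq L$ satisfy $|A(B,B')|\ge|A(K,L)|/d^2$. Apply Lemma 5.5 to the model on blocks. With probability at least $c\,\eta^{13}d^{-18}$, it has distinct clusters $\bar W,\bar W'$ with
$$
|A(\bar W,\bar W')|\ge\frac{|A(K,L)|}{4d^8}.
$$

The clusters of this model are those of the random-cluster measure on $V$ with infinite couplings inside the blocks. By (A2), that measure can be coupled with $\phi$ so that each of its clusters is a union of $\phi$-clusters. On the event above, the triangle inequality gives $\phi$-clusters $W\subseteq\bar W$ and $W'\subseteq\bar W'$ with $|A(W,W')|\ge|A(K,L)|/(4d^{10})$. Lemma 5.6 completes the proof. ∎

*Proof of Theorem 2.4.* The lower bound follows from Theorem 2.3, applied with either model in the first position.

For the upper bound, write $\Delta=\Delta(J,J')$ and $A=J'-J$. Take as blocks the connected components of the graph $\{uv:\delta_{uv}(J)\le\Delta\}$. Distinct blocks $K,L$ have $\delta_J(K),\delta_J(L)>\Delta$, and therefore $|A(K,L)|\le\Delta$.

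Let $E$ be the set of spin configurations which are constant on each block. A union bound over a spanning forest gives $\mathbb P_J(E^c)\le d\Delta/2$. In a configuration $x\in E$, at most $d^2/4$ pairs of blocks disagree. So the log-likelihood ratio satisfies $|\ell(x)-\ell(\mathbf 1)|\le d^2\Delta/2$ on $E$, where $\mathbf 1$ is the all-plus configuration.

Define $E'$ from $J'$ in the same way. Both laws give $E\cup E'$ probability at least $1-d\Delta/2$, and $\ell$ varies by at most $d^2\Delta$ on this set. The two conditional laws on it are therefore within total variation $1-e^{-d^2\Delta}\le d^2\Delta$. Hence $\mathrm{TV}(J,J')\le d^2\Delta+d\Delta$. ∎

## 6. Discussion

Up to a polynomial, the difficulty of learning a ferromagnet is determined by its largest pairwise correlation. The difficulty of testing a property is determined by whether the two hypotheses still differ after frozen spins are merged. Large degree and low temperature matter only through the freezing that they cause.

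Three questions remain. The first is to find the correct exponents. The second is whether polynomial time and logarithmic sample size can be achieved together, since the decoder of Corollary 2.7 searches over all graphs. The third is whether $\mathrm{poly}(1/\delta,1/\theta)\log d$ samples suffice when the nonzero couplings are arbitrary numbers above $\theta$. Our proof of Theorem 2.6 uses their discreteness.

## Appendix A. Auxiliary Results

Consider a finite multigraph with couplings $J_e\ge0$, and put $p_e=1-e^{-2J_e}$. The random-cluster measure gives a set $\omega$ of *open* edges the probability
$$
\phi(\omega)\propto2^{k(\omega)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e),
$$
where $k(\omega)$ is the number of clusters. Replacing parallel edges by one edge with the sum of their couplings does not change the law of the partition into clusters. Facts (A1)–(A4) are standard; see Grimmett (2006, Chapters 1–3).

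**(A1) Edwards–Sokal coupling.** Giving independent uniform signs to the clusters produces a sample from $\mathbb P_J$. In particular $\Sigma_{uv}=\phi(u\leftrightarrow v)$.

**(A2) FKG inequality and monotonicity.** Two increasing functions of $\omega$ are positively correlated, and so are two decreasing functions. If $J\le J'$ entrywise, with infinite values allowed, the two measures can be coupled so that $\omega\subseteq\omega'$.

**(A3) Single edges.** Given all other edges, $e$ is open with probability $1-e^{-2J_e}$ if its endpoints are connected without it, and with probability $\tanh J_e$ otherwise. Hence the conditional law of any set of edges, given the rest, lies stochastically between the two corresponding product measures. Attaching a leaf does not change the law of the other edges, and its edge is independently open with probability $\tanh J_e$.

**(A4) Markov property.** Given that $W$ is a cluster, the edges inside $V\setminus W$ follow the random-cluster measure of $J$ restricted to $V\setminus W$.

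**(A5) Conditional association** (van den Berg, Häggström and Kahn, 2006, Theorem 2.1). For a vertex set $S$, let $\mathcal E_S$ be the set of edges on open paths starting in $S$. Let $S,T$ be disjoint. Let $F,G$ be functions of $(\mathcal E_S,\mathcal E_T)$, each increasing in $\mathcal E_S$ and decreasing in $\mathcal E_T$. Then $F$ and $G$ are positively correlated under $\phi(\,\cdot\mid S\nleftrightarrow T)$.

By (A3), all edges leaving $K$ are closed with probability at least $e^{-2J(K,K^c)}$. This gives the first bound in (2.2). For the second, use (A2) to reduce to $m$ parallel paths of length two with couplings $\theta$. There the odds that $X_u=X_v$ equal $\cosh(2\theta)^m$.

## Appendix B. The Dimension-Free Bound

Part (ii) of Theorem 5.1 is free of the dimension when $\kappa(S)$ is proportional to $|S|$. The next lemma provides this when $S$ is covered by edges which are neither weak nor frozen.

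**Lemma B.1 (Many Clusters).** *Let $0<\theta,\delta\le1$. Let $U$ be a nonempty set of pairs with $J_e\ge\theta$ and $\delta_e\ge\delta$ for all $e\in U$, and let $V(U)$ be the set of their endpoints. Then*
$$
\kappa(V(U))\ge2|U|(\theta\delta/4)^9.
$$

*Proof.* Split each $e\in U$ into parallel edges with couplings $\theta$ and $J_e-\theta$. From now on, $U$ denotes the copies with coupling $\theta$. Let $\omega_0$ be the set of open edges outside $U$ under $\phi$. Give the edges of $U$ independent exponential clocks of rate $\theta$, and let $\omega_t$ consist of $\omega_0$ and the edges whose clocks ring by time $t$. Since $1-e^{-\theta}\le\tanh\theta$, (A3) shows that $\phi$ lies stochastically between the laws of $\omega_1$ and $\omega_2$.

Let $k(t)$ be the expected number of $\omega_t$-clusters meeting $V(U)$. Let $r(t)$ be the expected number of edges of $U$ joining distinct $\omega_t$-clusters. Then $r$ is nonincreasing, and
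$$
k'=-\theta r,\qquad k(0)\le2|U|,\qquad r(1)\ge\delta|U|,\qquad \kappa(V(U))\ge k(2).
$$
Integrating over $[1/2,1]$ gives $k(1/2)\ge\theta\delta|U|/2$. By the mean value theorem, some $s\in[0,1/2]$ satisfies
$$
\frac{\theta r(s)}{k(s)}=2\log\frac{k(0)}{k(1/2)}\le2\log\frac4{\theta\delta}.
$$

An $\omega_s$-cluster with $j$ outgoing edges of $U$ is still a cluster at time $2$ with conditional probability at least $e^{-2\theta j}$. The expected sum of $j$ over the clusters meeting $V(U)$ is $2r(s)$. By Jensen's inequality,
$$
k(2)\ge k(s)\exp\Big(-\frac{4\theta r(s)}{k(s)}\Big)\ge\frac{\theta\delta|U|}2\Big(\frac{\theta\delta}4\Big)^8.\qquad∎
$$

*Proof of Theorem 2.6.* Put $\delta=\delta(J)/2$. If $\delta(J')<\delta$, the two correlation matrices differ by more than $\delta$ and we are done. So assume that both models have separation at least $\delta$. The two models now play symmetric roles.

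Let $A=J'-J$. Let $H$ be the graph of nonzero entries of $A$, let $h$ be its number of edges, and let $S$ be the set of their endpoints. After exchanging the models if necessary, at least $h/2$ edges of $H$ have $J_e\ge J'_e+\theta$. We work with the random-cluster measure of $J$.

*Step 1: many isolated vertices.* By Lemma B.1, $\kappa(S)\ge(\theta\delta/4)^9h$. Since $|S|\le2h$, Theorem 5.1(ii) gives
$$
\sum_{u\in S}\iota_u(S)\ge\sigma h,\qquad \sigma=\frac{\delta^2}{256}\Big(\frac{\theta\delta}4\Big)^{27}.
$$
Put $D=4/\sigma$. At most $\sigma h/2$ vertices have degree greater than $D$ in $H$. The other vertices of $S$ can be properly colored with at most $2D$ colors. So there is an independent set $I\subseteq S$ of $H$, with all degrees at most $D$, such that
$$
\sum_{u\in I}\iota_u(S)\ge\frac{\sigma^2h}{16}.
$$

*Step 2: preventing cancellation.* Let $N(u)$ be the neighborhood of $u\in I$ in $H$. By Theorem 5.1(i), some $v(u)\in N(u)$ is isolated in $N(u)$ with probability at least $\delta^2/(4D)$. Let $E_u$ be the event that $u$ is isolated in $S$ and $v(u)$ is isolated in $N(u)$. Both conditions are decreasing, so the FKG inequality gives
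$$
\sum_{u\in I}\phi(E_u)\ge\frac{\delta^2\sigma^3h}{256}.
$$
Put $\beta_u=\sum_{v\in N(u)}A_{uv}X_v$, with $X$ generated as in (A1). On $E_u$, reversing the sign of the cluster of $v(u)$ changes $\beta_u$ by at least $2\theta$. So $|\beta_u|\ge\theta$ with conditional probability at least $1/2$ given any configuration in $E_u$.

*Step 3: the divergence.* Let $I_\omega$ be the set of vertices of $I$ which are isolated in $S$. Let $\mathcal F$ be generated by $\omega$ and by the signs of all clusters which avoid $I_\omega$. The spins in $S\setminus I_\omega$ are $\mathcal F$-measurable. Given $\mathcal F$, the spins in $I_\omega$ are independent and uniform. As $I$ is independent in $H$,
$$
Q:=\sum_{u<v}A_{uv}X_uX_v=Q_0+\sum_{u\in I_\omega}\beta_uX_u,
$$
where $Q_0$ and these $\beta_u$ are $\mathcal F$-measurable. By Jensen's inequality,
$$
\mathrm{KL}(J,J')=\log\mathbb Ee^Q-\mathbb EQ\ \ge\ \mathbb E\log\mathbb E[e^Q\mid\mathcal F]-\mathbb EQ_0=\mathbb E\sum_{u\in I_\omega}\log\cosh\beta_u.
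$$
By Step 2, the right side is at least $c\,\theta^2\delta^2\sigma^3h$.

Finally, every coupling of either model is at most $\operatorname{artanh}(1-\delta)\le1/\delta$, by (A1) and (A3). So (1.1) gives
$$
\mathrm{KL}(J,J')\le\frac h\delta\,\|\Sigma(J)-\Sigma(J')\|_{\max}.
$$
The factor $h$ cancels, and the correlation gap is at least $c\,\theta^2\delta^3\sigma^3\ge c\,\theta^{83}\delta^{90}$. ∎

## Appendix C. Analysis of the Algorithm

*Proof of Theorem 3.1.* Put $m=\binom d2$, and let $J^\circ$ be $J$ with its entries truncated at $\Lambda$. The two models agree conditionally on the event that $X_u=X_v$ for all truncated pairs. In either model, each such pair disagrees with probability at most $e^{-2\Lambda}$, by (A1) and (A3). Hence
$$
\mathrm{TV}(J,J^\circ)\le me^{-2\Lambda}\le\frac{\alpha^2}{2n^2}.
$$
At a total cost of $\alpha/2$ in probability, we may therefore assume that the data come from $J^\circ$ and that the draws $Y^{(t)}$ are exact.

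As a function of the entries $B_{uv}$ with $u<v$, the loss $\mathcal L(B)=\mathrm{KL}(J^\circ,B)$ is convex with gradient $\Sigma(B)-\Sigma(J^\circ)$. Given the past,
$$
G_t=Y^{(t)}Y^{(t)\top}-X^{(t)}X^{(t)\top}
$$
is an unbiased estimate of this gradient at $J^{(t)}$. It satisfies $\langle G_t,G_t\rangle\le4m$.

We use the usual analysis of projected gradient descent (Zinkevich, 2003), with step $\tau=\Lambda/(2\sqrt n)$. Projection does not increase the Euclidean distance to $J^\circ$. Expanding the squared distance and telescoping gives
$$
\sum_{t\le n}\langle G_t,J^{(t)}-J^\circ\rangle\le\frac{\Lambda^2m}{2\tau}+2\tau mn=2\Lambda m\sqrt n.
$$
Each summand lies in $[-2\Lambda m,2\Lambda m]$, and by convexity its conditional mean is at least $\mathcal L(J^{(t)})$. By the Azuma–Hoeffding inequality, with probability at least $1-\alpha/2$,
$$
\mathcal L(\hat J)\le\frac1n\sum_{t\le n}\mathcal L(J^{(t)})\le\frac{\Lambda m}{\sqrt n}\Big(2+\sqrt{8\log(2/\alpha)}\Big)\le5\Lambda m\sqrt{\frac{\log(2/\alpha)}n}.
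$$
Pinsker's inequality and the bound on $\mathrm{TV}(J,J^\circ)$ now give $\mathrm{TV}(J,\hat J)\le\varepsilon_n$.

Both $J$ and $\hat J$ are ferromagnets, so Theorem 2.3 applies with either one in the first position. This proves (3.1). The last assertion follows by taking $K$ and $L$ to be singletons. The running time is that of $n$ calls to the sampler and $O(nd^2)$ arithmetic operations. ∎
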